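\documentclass{article}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{indentfirst}

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem*{remark}{Remark}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\id}{\mathrm{id}}

\begin{document}
\title{Atomic Inclusions and the Minimal Actions of Compact Quantum Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a compact quantum group with countable dual has a minimal action approximated by finite dimensional invariant subalgebras if and only if it is coamenable and of Kac type.
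This rules out all inductive limits of finite dimensional actions of $SU_q(2)$, $0<q<1$.
The proof computes the index of an irreducible inclusion of factors of any type from atomic subalgebras which approximate it.
No trace and no conditional expectation onto these subalgebras is needed.
\end{abstract}
\tableofcontents

\section{Introduction}

An action of a compact quantum group on a von Neumann algebra is minimal if every irreducible representation occurs and the fixed point algebra has trivial relative commutant.
For a compact group the easiest way to get one is to take an infinite tensor product of matrix algebras.
This still works for coamenable quantum groups of Kac type - see \cite{HY00,Va05} - and their minimal actions on the hyperfinite $\text{II}_1$ factor $R$ are unique \cite{MT07}.

It does not work for $SU_q(2)$.
Izumi \cite{Iz02} found that the relative commutant of a product action is a Poisson boundary, which is not trivial when $0<q<1$.
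Tomatsu \cite{To15} then showed that the faithful product actions of a $q$-deformation are induced from the maximal torus.
Minimal actions of $SU_q(n)$ do exist \cite{Ue99}, but they were obtained from free products.

One might suspect that product actions are just too special.
The factor could be generated by multi-matrix algebras with any invariant embeddings, and its representation need not come from a product state.
The suspicion is reinforced by recent work on subfactors.
Wan and Wu \cite{WW26} obtained irreducible subfactors of $R$ of every index at least $16$ as limits of finite dimensional inclusions, and Bisch and Nicoara \cite{BN26} have subfactors of $R$ with principal graph $A_\infty$ at every index at least $20$.
The latter have the same standard invariant as the subfactors coming from minimal actions of $SU_q(2)$.
So we ask which compact quantum groups have a minimal action that can be approximated, in any way at all, by finite dimensional invariant subalgebras.

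The natural tool is a comparison between the index of a subfactor and the norm of a graph.
Pimsner and Popa \cite{PP91} made such a comparison for $\text{II}_1$ subfactors approximated by finite dimensional pairs.
Popa \cite{Po23} proved that an extremal $\text{II}_1$ subfactor has index $\|\Lambda\|^2$ if it is the range of a compatible norm one projection from an atomic inclusion with graph $\Lambda$ and an invariant trace.
But we cannot apply these results.
Our fixed point algebra may be of type III, and there may be no conditional expectation onto any of the finite dimensional subalgebras.

What we observe is that one never has to project onto the subalgebras.
Each of them carries an almost optimal expectation, given by its graph, and this differs from the ambient expectation by one operator in a relative commutant.
These operators are uniformly bounded, so we can take a weak limit.
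The ingredients are the Pimsner-Popa inequality \cite{PP86} and the comparison of two expectations through the relative commutant, as in Hiai's work on the minimal index \cite{Hi88}.

This gives the index of the limit (Theorem \ref{limit}), and it also removes the trace from Popa's theorem (Proposition \ref{retract}).
We then apply it to the subfactors of a minimal action and get a complete answer to our question (Theorem \ref{main}): the quantum group has to be coamenable and of Kac type.

We should say plainly where we fall short.
Popa \cite{Po23} conjectures that the index of every irreducible subfactor of $R$ is the squared norm of a graph.
We do not settle this.
Theorem \ref{limit} gives that conclusion, for factors of any type, only when the inclusion can be approximated by atomic ones.

\section{Atomic Inclusions}

All subalgebras contain the unit, and ``c.p.'' stands for completely positive.
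For a faithful normal conditional expectation $E:M\to N$ we let
\begin{center}
$\Ind E=\inf\{\lambda>0~|~\lambda E-\id \text{ is c.p. on } M\}$.
\end{center}
For factors this is the Jones-Kosaki index \cite{J83,Ko86}, by \cite{PP86,BDH88}.
The minimal index $[M:N]_0$ is the infimum of $\Ind E$ over all such $E$.
An irreducible inclusion of factors has at most one such expectation, and for an extremal $\text{II}_1$ subfactor the trace preserving one has minimal index \cite{Hi88}.

\subsection{Graphs and Weights}

A von Neumann algebra is atomic if it is a direct sum of type I factors.
Let $A\subset B$ be atomic and write
\begin{center}
$A\cong\bigoplus_{i\in I}B(H_i)$, \quad $B=\bigoplus_{j\in J}B(K_j)$, \quad $K_j=\bigoplus_{i\in I}H_i\otimes L_{ij}$.
\end{center}
The inclusion matrix is $\Lambda=(\dim L_{ij})$, and $A'\cap B=\bigoplus_{i,j}B(L_{ij})$.

Suppose $E:B\to A$ is a faithful normal conditional expectation.
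For each $i$ it gives a faithful normal state on $\bigoplus_jB(L_{ij})$, and these states determine $E$.
Choose orthonormal bases of the $L_{ij}$ which diagonalize their densities.
We regard a basis vector $e$ of $L_{ij}$ as an edge with ends $s(e)=i$ and $t(e)=j$, and we write $\rho_e>0$ for its eigenvalue.
Then
\begin{center}
$K_j=\bigoplus_{t(e)=j}H_{s(e)}$,
\end{center}
and $x\in B$ has diagonal blocks $x_{ee}\in B(H_{s(e)})$.

\begin{definition}
A weight is a family of numbers $\sigma_e>0$ with $\sum_{s(e)=i}\sigma_e\leq 1$ for all $i$.
We define a normal c.p. map $E_\sigma:B\to A$ and a number $c(\sigma)\in(0,\infty]$ by
\begin{center}
$E_\sigma(x)_i=\sum\limits_{s(e)=i}\sigma_e x_{ee}$, \qquad $c(\sigma)=\sup\limits_{j\in J}\sum\limits_{t(e)=j}\sigma_e^{-1}$.
\end{center}
\end{definition}

In this notation $E=E_\rho$.

\begin{lemma}\label{cp}
The map $\mu E_\sigma-\id$ is c.p. if and only if $c(\sigma)\leq\mu$.
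\end{lemma}
\begin{proof}
Tensoring with $\mathrm{Mat}_r(\mathbb{C})$ only replaces $H_i$ by $H_i\otimes\mathbb{C}^r$.
So for the ``if'' part it is enough to check positivity.
Let $x\geq 0$ and $\xi=(\xi_e)\in K_j$. By Cauchy-Schwarz,
\begin{align*}
\langle x\xi,\xi\rangle=\Big\|\sum_{t(e)=j}x^{1/2}\xi_e\Big\|^2
&\leq\Big(\sum_{t(e)=j}\sigma_e^{-1}\Big)\sum_{t(e)=j}\sigma_e\langle x_{ee}\xi_e,\xi_e\rangle\\
&\leq c(\sigma)\langle E_\sigma(x)\xi,\xi\rangle .
\end{align*}

Conversely, take a finite set $S$ of edges ending at $j$.
For $r=|S|$ we can choose unit vectors $\eta_e\in H_{s(e)}\otimes\mathbb{C}^r$, $e\in S$, such that those with the same $s(e)$ are orthogonal.
Let $\xi=(\sigma_e^{-1/2}\eta_e)_{e\in S}$, and let $x$ be the rank one operator $|\xi\rangle\langle\xi|$ on $K_j\otimes\mathbb{C}^r$.
Then $(E_\sigma\otimes\id)(x)$ is a projection.
Hence $\sum_{e\in S}\sigma_e^{-1}=\|x\|\leq\mu$.
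\end{proof}

\begin{lemma}\label{norm}
$\|\Lambda\|^2=\inf_\sigma c(\sigma)$.
\end{lemma}
\begin{proof}
For a weight $\sigma$ and finitely supported nonnegative vectors $a$ on $I$ and $b$ on $J$, we have
\begin{align*}
\sum_e a_{s(e)}b_{t(e)}\leq\Big(\sum_e\sigma_e a_{s(e)}^2\Big)^{1/2}\Big(\sum_e\sigma_e^{-1}b_{t(e)}^2\Big)^{1/2}\leq c(\sigma)^{1/2}\|a\|\|b\|.
\end{align*}
So $\|\Lambda\|^2\leq c(\sigma)$.

Now let $\mu>\|\Lambda\|^2$.
We may work on one connected component of the graph at a time.
Let $T$ be its adjacency operator and $v$ one of its vertices.
The series $f=\sum_{n\geq0}\mu^{-n/2}T^n\delta_v$ converges in $\ell^2$.
It is strictly positive on the component and satisfies $Tf\leq\sqrt\mu f$.
Put
\begin{center}
$\sigma_e=\dfrac{f(t(e))}{\sqrt\mu\, f(s(e))}$.
\end{center}
The inequality $Tf\leq\sqrt\mu f$ on $I$ says that $\sigma$ is a weight, and on $J$ it says that $c(\sigma)\leq\mu$.
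\end{proof}

\subsection{Changing the Expectation}

The weight in Lemma \ref{norm} has nothing to do with $E$.
But we can recover $E_\sigma$ from $E$ and a single operator, whose norm does not depend on the graph.

\begin{definition}
Let $E:M\to N$ be a faithful normal conditional expectation and $\mu>0$.
A $\mu$-density for $E$ is a positive element $k\in N'\cap M$ such that
\begin{enumerate}
\item $E(k)\leq 1$,
\item the map $x\mapsto \mu E(kx)-x$ is c.p. on $M$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{density}
Let $A\subset B$ be atomic, and let $E:B\to A$ have $\Ind E\leq\lambda<\infty$.
Then $\|\Lambda\|^2\leq\lambda$.
For every $\mu>\|\Lambda\|^2$, there is a $\mu$-density $k$ for $E$ with $\|k\|\leq\lambda$.
\end{proposition}
\begin{proof}
By Lemma \ref{cp} we have $c(\rho)\leq\lambda$.
So $\|\Lambda\|^2\leq\lambda$ by Lemma \ref{norm}, and $\rho_e^{-1}\leq\lambda$ for every edge.

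Take a weight $\sigma$ with $c(\sigma)\leq\mu$.
Let $k\in A'\cap B$ act as $\sigma_e/\rho_e$ on the summand of $K_{t(e)}$ labelled by $e$.
As $\sigma_e\leq1$, we have $0\leq k\leq\lambda$.
Moreover $E(kx)=E_\sigma(x)$ for all $x\in B$.
Thus $E(k)\leq1$, and the second condition is Lemma \ref{cp}.
\end{proof}

\begin{example}
Let $A=\mathbb{C}$ and $B=\mathrm{Mat}_2(\mathbb{C})$, with $\rho=(t,1-t)$.
Then $\Ind E=\frac{1}{t(1-t)}$ while $\|\Lambda\|^2=4$.
The weight $(\frac12,\frac12)$ gives the $4$-density $\mathrm{diag}(\frac{1}{2t},\frac{1}{2(1-t)})$.
It is a scalar exactly when $\Ind E=\|\Lambda\|^2$.
\end{example}

\section{The Index of a Limit}

\begin{definition}\label{approx}
A net $(B_\iota)$ of von Neumann subalgebras approximates $M$ if every $x\in M$ is the $*$-strong limit of a bounded net $x_\iota\in B_\iota$.
\end{definition}

The $B_\iota$ need not be nested.
An increasing family with weakly dense union gives such a net by Kaplansky's density theorem.
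(One indexes it again by the finite subsets of $M$ and the $*$-strong neighbourhoods of $0$.)

Let $E:M\to N$ be a faithful normal conditional expectation.
We call $B\subset M$ an atomic piece if $E(B)\subset B$ and both $B$ and $E(B)=B\cap N$ are atomic.
Its graph is the graph of $E(B)\subset B$.
Our goal in this section is the following theorem.

\begin{theorem}\label{limit}
Let $N\subset M$ be factors and $\Ind E<\infty$.
Suppose $M$ is approximated by atomic pieces $B_\iota$ with graphs $\Lambda_\iota$. Then
\begin{center}
$[M:N]_0\leq\liminf_\iota\|\Lambda_\iota\|^2\leq\limsup_\iota\|\Lambda_\iota\|^2\leq\Ind E$.
\end{center}
In particular, if $N'\cap M=\mathbb{C}$ then $\|\Lambda_\iota\|^2\to\Ind E$.
\end{theorem}

\subsection{Limits of Densities}

In the first lemma the algebras need not be factors.

\begin{lemma}\label{weak}
Suppose $\Ind E<\infty$ and $M$ is approximated by atomic pieces $B_\iota$ with $\|\Lambda_\iota\|^2<\mu$ for all $\iota$.
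Then $E$ has a $\mu$-density.
\end{lemma}
\begin{proof}
Put $A_\iota=E(B_\iota)$ and $\lambda=\Ind E$.
The restriction of $E$ to $B_\iota$ has index at most $\lambda$.
By Proposition \ref{density} it has a $\mu$-density $k_\iota\in A_\iota'\cap B_\iota$ with $\|k_\iota\|\leq\lambda$.
After passing to a subnet, $k_\iota$ converges $\sigma$-weakly to some $k\geq0$ in $M$.
Since $E$ is normal, $E(k)\leq1$.

Note that if $z_\iota\to z$ is bounded and $*$-strongly convergent, then $k_\iota z_\iota\to kz$ and $z_\iota k_\iota\to zk$ $\sigma$-weakly.

Let $x\in N$ and take $x_\iota\in B_\iota$ as in Definition \ref{approx}.
A normal unital c.p. map is $*$-strongly continuous on bounded sets, so $E(x_\iota)\to x$ $*$-strongly.
As $E(x_\iota)\in A_\iota$ commutes with $k_\iota$, we get $kx=xk$.
Hence $k\in N'\cap M$.

Finally let $y_1,\dots,y_r\in M$, with bounded approximating nets $y_{a,\iota}\in B_\iota$.
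For each $\iota$ the matrix
\begin{center}
$\big[\,\mu E(k_\iota y_{a,\iota}^*y_{b,\iota})-y_{a,\iota}^*y_{b,\iota}\,\big]_{a,b=1}^r$
\end{center}
is positive.
It converges $\sigma$-weakly to $[\mu E(ky_a^*y_b)-y_a^*y_b]_{a,b}$, which is therefore positive.
So $x\mapsto\mu E(kx)-x$ is c.p.
\end{proof}

\begin{lemma}\label{minimal}
If $N\subset M$ are factors and $E$ has a $\mu$-density, then $[M:N]_0\leq\mu$.
\end{lemma}
\begin{proof}
Let $k$ be the density and $F(x)=E(kx)$.
This is a normal $N$-bimodule map from $M$ to $N$.
Since $\mu F-\id$ is c.p., $F$ is c.p. and faithful.
The element $F(1)=E(k)$ is central in $N$, so it is a number $c\in(0,1]$.
Thus $c^{-1}F$ is a faithful normal conditional expectation, and
\begin{center}
$\mu c^{-1}F-\id=(\mu F-\id)+\mu(c^{-1}-1)F$
\end{center}
is c.p.
\end{proof}

\begin{proof}[Proof of Theorem \ref{limit}]
The last inequality is in Proposition \ref{density}.
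If $\mu>\liminf_\iota\|\Lambda_\iota\|^2$, then $\|\Lambda_\iota\|^2<\mu$ along a subnet, which still approximates $M$.
Lemmas \ref{weak} and \ref{minimal} give $[M:N]_0\leq\mu$.
\end{proof}

\subsection{Restrictions on the Index}

Let $\mathbb{E}^2$ be the set of squared norms of finite or infinite bipartite graphs.
It is closed, and its intersection with $[1,2+\sqrt5]$ is countable - see \cite{GHJ89,Po23}.

\begin{corollary}
If an irreducible finite index inclusion of factors is approximated by atomic pieces, its index lies in $\mathbb{E}^2$.
\end{corollary}

The same densities work when the atomic algebras are outside $M$.

\begin{proposition}\label{retract}
Let $N\subset M$ be factors with $\Ind E=[M:N]_0<\infty$.
Let $A\subset B$ be atomic with graph $\Lambda$, and suppose $N\subset A$ and $M\subset B$.
Assume there are
\begin{enumerate}
\item a faithful normal conditional expectation $\mathcal{E}:B\to A$ with $\Ind\mathcal{E}\leq\Ind E$,
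\item a norm one projection $\Phi:B\to M$ with $\Phi\circ\mathcal{E}=E\circ\Phi$.
\end{enumerate}
Then $\Ind E=\|\Lambda\|^2$.
\end{proposition}
\begin{proof}
By Proposition \ref{density}, $\|\Lambda\|^2\leq\Ind E$, and $\mathcal{E}$ has a $\mu$-density $k$ for every $\mu>\|\Lambda\|^2$.
The map $\Phi$ is a c.p. $M$-bimodule map by Tomiyama's theorem.
So $\Phi(k)$ is positive and commutes with $N$, and for $x\in M$ we have
\begin{center}
$\mu E(\Phi(k)x)-x=\Phi(\mu\mathcal{E}(kx)-x)$.
\end{center}
Also $E(\Phi(k))=\Phi(\mathcal{E}(k))\leq1$.
Hence $\Phi(k)$ is a $\mu$-density for $E$, and Lemma \ref{minimal} applies.
\end{proof}

\begin{remark}
When $N\subset M$ is of type $\text{II}_1$ and $\mathcal{E}$ preserves a semifinite trace on $B$, this is Theorem 1.1 of \cite{Po23}.
\end{remark}

\section{Minimal Actions}

Let $G$ be a compact quantum group with Haar state $h$.
We follow \cite{NT13} for the general theory.
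All representations are unitary and finite dimensional, $U\in B(H)\otimes L^\infty(G)$, and the tensor product is $U\otimes V=U_{13}V_{23}$.
We write $\dim U=\dim H$, and $d_U\geq\dim U$ for the quantum dimension.
Recall that $G$ is of Kac type if and only if $d_U=\dim U$ for all $U$.

An action of $G$ is a normal injective unital $*$-homomorphism $\alpha:M\to M\otimes L^\infty(G)$ with $(\alpha\otimes\id)\alpha=(\id\otimes\Delta)\alpha$.
Let $N=M^\alpha$.
A $U$-column is an element $v\in H\otimes M$ such that $U_{13}(\id\otimes\alpha)(v)=v\otimes1$.

\begin{definition}
We call the action $\alpha$
\begin{enumerate}
\item minimal if $N'\cap M=\mathbb{C}$ and there is a nonzero $U$-column for every irreducible $U$,
\item approximately finite if $M$ is approximated by finite dimensional subalgebras $A_\iota$ with $\alpha(A_\iota)\subset A_\iota\otimes L^\infty(G)$.
\end{enumerate}
\end{definition}

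Any inductive limit of finite dimensional actions is approximately finite, in every representation to which it extends.
The rest of the paper proves the following.

\begin{theorem}\label{main}
Suppose $\Irr G$ is countable.
Then $G$ has an approximately finite minimal action if and only if $G$ is coamenable and of Kac type.
\end{theorem}

Let $\Gamma_U$ be the fusion operator on $\ell^2(\Irr G)$, with entries $\dim\Hom_G(z,U\otimes y)$.
We have $\Gamma_U^*=\Gamma_{\bar U}$ and $\|\Gamma_U\|\leq\dim U$.
We will use the equivalence of the following three conditions \cite{Ba99,HI98,Ky08}.
\begin{enumerate}
\item $G$ is coamenable.
\item $\|\Gamma_U\|=\dim U$ for every representation $U$.
\item For every representation $U$ and $\varepsilon>0$ there is a nonempty finite set $F\subset\Irr G$ with
\begin{center}
$\sum\limits_{y\in F_U}(\dim y)^2\geq(1-\varepsilon)\sum\limits_{y\in F}(\dim y)^2$,
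\end{center}
where $F_U$ is the set of $y\in F$ such that all irreducible summands of $U\otimes y$ are in $F$.
\end{enumerate}

\subsection{The Inclusions $N\subset M_U$}

We recall the Wassermann type inclusions of an action (see \cite{Ue99}).
Given a representation $U$ on $H$, not necessarily irreducible, $G$ acts on $B(H)\otimes M$ by
\begin{center}
$\alpha_U(y)=U_{13}(\id\otimes\alpha)(y)U_{13}^*$.
\end{center}
Let $M_U$ be the fixed point algebra. It contains $N=1\otimes N$.

There is a positive invertible $\rho_U\in B(H)$, given by the Woronowicz characters, such that the state $\varphi_U=d_U^{-1}\Tr(\rho_U\,\cdot\,)$ satisfies
\begin{center}
$(\varphi_U\otimes\id)(U^*(b\otimes1)U)=\varphi_U(b)1$, \quad $b\in B(H)$.
\end{center}
It commutes with $\End_G(H)$.
On any invariant subspace the traces of $\rho_U$ and $\rho_U^{-1}$ both equal the quantum dimension of that subspace.

So $E=\varphi_U\otimes\id$ is a faithful normal conditional expectation from $M_U$ onto $N$.
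The Cauchy-Schwarz estimate of Lemma \ref{cp}, applied in $B(H)\otimes M$, gives
\begin{center}
$\Ind E\leq d_U\Tr(\rho_U^{-1})=d_U^2$.
\end{center}
If $N'\cap M=\mathbb{C}$, then the commutant of $N$ in $B(H)\otimes M$ is $B(H)\otimes1$, and hence
\begin{equation}\label{commutant}
N'\cap M_U=\End_G(H)\otimes1.
\end{equation}

The next two lemmas amount to the known fact that $N\subset M_U$ has minimal index $d_U^2$.
We prove them in the form we need.
Let $M$ act on a Hilbert space $L$.

\begin{lemma}\label{columns}
Suppose $\alpha$ is minimal and $V$ is a representation on $K$.
Then the ranges of the $V$-columns $v:L\to K\otimes L$ span a dense subspace.
\end{lemma}
\begin{proof}
Let $z$ be the projection onto the closed span.
It is the supremum of the supports of the elements $vv^*\in M_V$, so $z\in M_V$.
If $x\in N$ and $v$ is a column, so is $(1\otimes x)v$.
Hence $z$ commutes with $N$, and $z\in\End_G(K)\otimes1$ by \eqref{commutant}.
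If $z\neq1$, choose an irreducible subrepresentation under $1-z$.
A nonzero column for it is a $V$-column with range under $1-z$, a contradiction.
\end{proof}

\begin{lemma}\label{lower}
Suppose $\alpha$ is minimal.
If $E:M_U\to N$ has a $\mu$-density, then $d_U^2\leq\mu$.
\end{lemma}
\begin{proof}
By \eqref{commutant} the density is $k\otimes1$ with $k\in\End_G(H)$.
Put $\psi=\varphi_U(k\,\cdot\,)$, so that $\psi(1)\leq1$.
Since $k$ commutes with $\rho_U$, there is an orthonormal basis $(\xi_a)$ of $H$ which diagonalizes the density matrix $d_U^{-1}\rho_Uk$ of $\psi$.
Let $\sigma_a\geq0$ be its eigenvalues.

Let $\bar U$ be the conjugate representation on $\bar H$.
There is an invariant vector $r=\sum_a\xi_a\otimes\eta_a$ for $U\otimes\bar U$, where $(\eta_a)$ is a linear basis of $\bar H$.
Put $y=|r\rangle\langle r|\otimes1$. This is a positive element of $M_{U\otimes\bar U}$.

If $v,w$ are $\bar U$-columns, then $(1\otimes v)^*y(1\otimes w)\in M_U$.
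Indeed, number the legs $H,\bar H,M,L^\infty(G)$.
Applying $\alpha$ on the third leg turns $y$ into $\bar U_{24}^*U_{14}^*yU_{14}\bar U_{24}$ and $w$ into $\bar U_{24}^*w$.
The factors $\bar U_{24}$ cancel, and $U_{14}$ commutes with $v$ and $w$.

Now take $\bar U$-columns $v_1,\dots,v_n$.
We apply the c.p. map $\mu(\psi\otimes\id)-\id$ of $M_U$ to the positive matrix $[(1\otimes v_i)^*y(1\otimes v_j)]$.
This gives
\begin{center}
$[(1\otimes v_i)^*(Z\otimes1)(1\otimes v_j)]\geq0$, \quad where \quad $Z=\mu\,1\otimes\sum\limits_a\sigma_a|\eta_a\rangle\langle\eta_a|-|r\rangle\langle r|$.
\end{center}
By Lemma \ref{columns}, $Z\geq0$.
Let $(\eta_a')$ be the basis dual to $(\eta_a)$.
Testing $Z$ on $\sum_ac_a\xi_a\otimes\eta_a'$ with $c_a$ real, we get
\begin{center}
$\mu\sum_a\sigma_ac_a^2\geq(\sum_ac_a)^2$.
\end{center}
So every $\sigma_a$ is positive, and $c_a=\sigma_a^{-1}$ gives $\sum_a\sigma_a^{-1}\leq\mu$.

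Finally let $k_1,\dots,k_m$ be the distinct eigenvalues of $k$.
The eigenspaces are invariant, say with quantum dimensions $d_1,\dots,d_m$.
Then
\begin{center}
$d_U^{-1}\sum_lk_ld_l=\sum_a\sigma_a\leq1$, \qquad $d_U\sum_lk_l^{-1}d_l=\sum_a\sigma_a^{-1}\leq\mu$.
\end{center}
Hence $d_U^2=(\sum_ld_l)^2\leq(\sum_lk_ld_l)(\sum_lk_l^{-1}d_l)\leq\mu$.
\end{proof}

\subsection{The Graph of a Finite Dimensional Action}

Let $A\subset M$ be a finite dimensional invariant subalgebra, and put $A_U=M_U\cap(B(H)\otimes A)$.
Then $E(A_U)=A^\alpha\subset A_U$, so $A_U$ is an atomic piece of $M_U$.
We do not assume that $A$ is a factor or that the action on it is inner.

\begin{lemma}\label{graph}
The graph $\Lambda$ of $A^\alpha\subset A_U$ satisfies $\|\Lambda\|\leq\|\Gamma_U\|$.
\end{lemma}
\begin{proof}
The finite dimensional equivariant right Hilbert $A$-modules form a semisimple module $C^*$-category over the representations of $G$ \cite{DY13}.
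Write $\Hom_A^G$ for its morphisms.
For simple modules $X,Y$ we let
\begin{center}
$T_U(Y,X)=\dim\Hom_A^G(Y,H\otimes X)$.
\end{center}
We have $T_{U\otimes V}=T_UT_V$, and $T_{\bar U}=T_U^t$ by Frobenius reciprocity.

Now $A^\alpha$ and $A_U$ are the endomorphism algebras of $A$ and $H\otimes A$, and the inclusion is given by tensoring with $1_H$.
So $\Lambda^t$ is a finite submatrix of $T_U$.
Let $X$ be a simple summand of $A$.
Forgetting the module structure, $X$ is a finite dimensional comodule, with a finitely supported multiplicity vector $[X]\in\ell^2(\Irr G)$.
For $W=\bar U\otimes U$ we get
\begin{align*}
(\Lambda\Lambda^t)^n(X,X)&\leq(T_U^tT_U)^n(X,X)=\dim\Hom_A^G(X,W^{\otimes n}\otimes X)\\
&\leq\dim\Hom_G(X,W^{\otimes n}\otimes X)=\langle(\Gamma_U^*\Gamma_U)^n[X],[X]\rangle\\
&\leq\|\Gamma_U\|^{2n}\|[X]\|^2.
\end{align*}
There are finitely many such $X$, and $\|\Lambda\|^2=\lim_n\Tr((\Lambda\Lambda^t)^n)^{1/n}$.
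\end{proof}

\begin{proposition}\label{necessary}
If $G$ has an approximately finite minimal action, then $d_U=\|\Gamma_U\|$ for every representation $U$.
\end{proposition}
\begin{proof}
Let $(A_\iota)$ be invariant finite dimensional subalgebras approximating $M$.
Then the algebras $B(H)\otimes A_\iota$ approximate $B(H)\otimes M$.
The normal conditional expectation $(\id\otimes\id\otimes h)\alpha_U$ onto $M_U$ maps $B(H)\otimes A_\iota$ into $(A_\iota)_U$.
Hence the atomic pieces $(A_\iota)_U$ approximate $M_U$.

Let $\mu>\|\Gamma_U\|^2$.
By Lemmas \ref{graph} and \ref{weak}, $E:M_U\to N$ has a $\mu$-density.
So $d_U^2\leq\mu$ by Lemma \ref{lower}.
This shows $d_U\leq\|\Gamma_U\|\leq\dim U\leq d_U$.
\end{proof}

\subsection{Product Actions}

The other direction goes back to \cite{HY00,Va05}.
We include a proof, since we need the tensor factors to be finite dimensional.
Assume in this part that $G$ is coamenable and of Kac type, and let $\tr$ denote normalized traces.

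Let $\ell^\infty(\hat G)=\prod_{y\in\Irr G}B(H_y)$.
Each representation $W$ gives a representation $\pi_W$ of $\ell^\infty(\hat G)$ whose image is $\End_G(H_W)'$.
The invariance of the Haar weight $\hat h=\sum_y(\dim y)\Tr_y$ says that
\begin{equation}\label{haar}
\sum_{y\in\Irr G}(\dim y)(\id\otimes\Tr_y)\pi_{W\otimes y}(a)=\hat h(a)1
\end{equation}
for finitely supported $a$.
Given a nonempty finite set $F\subset\Irr G$, put $V_F=\bigoplus_{y\in F}y^{\oplus\dim y}$.

\begin{lemma}\label{folner}
Suppose $F$ satisfies condition 3 above for $\bar W$ and $\varepsilon$.
Let $x\in B(H_W)$ have trace zero, and let $T$ commute with $\End_G(H_W\otimes H_{V_F})$. Then
\begin{center}
$|\tr((x\otimes1)T)|\leq\varepsilon\|x\|\|T\|$.
\end{center}
\end{lemma}
\begin{proof}
Write $\pi=\pi_{W\otimes V_F}$ and $T=\pi(a)$ with $\|a\|=\|T\|$.
Let $p$ be the central projection of $\ell^\infty(\hat G)$ supported on $F_{\bar W}$.
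If $z\in F_{\bar W}$ occurs in $W\otimes y$, then $y$ occurs in $\bar W\otimes z$, so $y\in F$.
Therefore only the terms with $y\in F$ contribute to \eqref{haar} for $ap$, and
\begin{center}
$(\id\otimes\tr)\pi(ap)=\dfrac{\hat h(ap)}{\dim V_F}1$.
\end{center}
It follows that $\tr((x\otimes1)\pi(ap))=0$.
Taking $a=1$ in the same formula gives $\tr\pi(p)\geq1-\varepsilon$.
So the remaining term $\tr((x\otimes1)\pi(a(1-p)))$ is at most $\varepsilon\|x\|\|T\|$ in absolute value.
\end{proof}

\begin{proposition}\label{sufficient}
If $\Irr G$ is countable, then $G$ has a minimal action on an infinite tensor product of matrix algebras with respect to the trace, which preserves each initial segment.
\end{proposition}
\begin{proof}
List the irreducible representations as $U_1,U_2,\dots$, with repetitions if there are only finitely many.
Let $W_0$ be trivial.
Given $W=W_{n-1}$, choose $F_n$ satisfying condition 3 for
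\begin{center}
$\bar W\oplus(\bar W\otimes U_n\otimes W)$ \quad and \quad $\varepsilon=2^{-n}$,
\end{center}
and put $W_n=W_{n-1}\otimes V_{F_n}$.

The actions $x\mapsto W_n(x\otimes1)W_n^*$ on $A_n=B(H_{W_n})$ are compatible with the embeddings $x\mapsto x\otimes1$.
They preserve the trace because $G$ is of Kac type.
So they extend to an action $\alpha$ on the tracial closure $M$ of $\bigcup_nA_n$.

Some $y\in F_n$ has all summands of $\bar W\otimes U_n\otimes W\otimes y$ in $F_n$.
By Frobenius reciprocity $\Hom_G(W_n,U_n\otimes W_n)\neq0$.
A nonzero intertwiner is a nonzero $U_n$-column with entries in $A_n$.

Now let $b\in N'\cap M$.
The trace preserving expectation of $b$ onto $A_n$ commutes with $A_n^\alpha=\End_G(H_{W_n})$ and has norm at most $\|b\|$.
If $x\in A_m$ has trace zero, Lemma \ref{folner} gives $|\tr(xb)|\leq2^{-n}\|x\|\|b\|$ for all $n>m$.
Hence $\tr(xb)=0$ for all such $x$ and all $m$, and $b$ is a scalar.
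\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose there is an approximately finite minimal action.
By Proposition \ref{necessary}, $\|\Gamma_U\|=\dim U=d_U$ for every $U$.
The second equality says that $G$ is of Kac type, and the first that it is coamenable.
The converse is Proposition \ref{sufficient}.
\end{proof}

\begin{example}
For the fundamental representation $U$ of $SU_q(2)$ with $0<q<1$, we have $\|\Gamma_U\|=2$ and $d_U=q+q^{-1}>2$.
So $SU_q(2)$ has no approximately finite minimal action, although it is coamenable.
The same holds for the $q$-deformation of every nontrivial simply connected semisimple compact Lie group, as none of these is of Kac type.
\end{example}

\begin{remark}
The countability of $\Irr G$ was used only in Proposition \ref{sufficient}.
Note also that Theorem \ref{main} does not forbid minimal actions on injective factors.
It says that when $G$ is not of Kac type, the finite dimensional algebras given by Connes' theorem \cite{Co76} can never be chosen invariant.
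\end{remark}

\end{document}
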